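\documentclass{amsart}
\usepackage{amssymb, amsmath}

\title{Endomorphisms of $\PP^N$ of critical height zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\hcrit}{\hat{h}_{\mathrm{crit}}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
We prove that an endomorphism of $\PP^N$ of degree at least $2$, defined over $\overline{\QQ}$, has critical height zero if and only if it is post-critically finite. The result holds in every dimension, with no exceptional maps. It gives Manin--Mumford and Bogomolov statements for the critical locus, and shows that post-critical finiteness is decidable.
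\end{abstract}

\maketitle

\section{Introduction}

A rational function of one variable over $\overline{\QQ}$ is post-critically finite exactly when each of its critical points has canonical height zero. These maps are thus the zeros of Silverman's critical height~\cite{silverman}, much as torsion points are the zeros of the N\'eron--Tate height. Our aim is to prove the same thing in all dimensions.

Let $f:\PP^N\to\PP^N$ be a morphism of degree $d\geq 2$ with critical divisor $C_f$. It is \emph{post-critically finite} (PCF) if $\bigcup_{n\geq 1}f^n(C_f)$ is algebraic. Over $\overline{\QQ}$, Ingram~\cite{explicit, regular} defines
\[\hcrit(f)=\hat{h}_f(C_f),\qquad \hat{h}_f(D)=\lim_{n\to\infty}\frac{h(f^n_*D)}{d^{nN}},\]
where $h(D)$ is the height of the coefficients of a form defining $D$. PCF maps have critical height zero, and so lower bounds for $\hcrit$ constrain them. Such bounds are due to Ingram for $N=1$~\cite{duke} and for certain families in higher dimension~\cite{regular}, and to Gauthier, Taflin, and Vigny on a dense open subset of moduli space~\cite{gtv}. They do not say which maps have critical height zero, and for $N\geq 2$ this is posed as an open problem in the introduction to~\cite{gtv}.

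\begin{theorem}\label{th:main}
Let $f:\PP^N\to\PP^N$ be a morphism of degree $d\geq 2$ defined over $\overline{\QQ}$. Then $\hcrit(f)=0$ if and only if $f$ is PCF.
\end{theorem}

For $N=1$ this is Northcott's theorem. For $N\geq 2$ the degree of the $n$th image of a hypersurface can be of order $d^{n(N-1)}$, and Northcott's theorem does not apply. The problem is instead of Bogomolov type.

\begin{corollary}\label{cor:bog}
For $f$ as in Theorem~\ref{th:main}, the following are equivalent:
\begin{enumerate}
\item $f$ is PCF;
\item the preperiodic points in $C_f$ are Zariski dense in $C_f$;
\item for every $\epsilon>0$, the points $x\in C_f(\overline{\QQ})$ with $\hat{h}_f(x)<\epsilon$ are Zariski dense in $C_f$.
\end{enumerate}
\end{corollary}

Iterating the critical locus will eventually certify that a PCF map is PCF. The theorem supplies a certificate in the other case.

\begin{corollary}\label{cor:decide}
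There is an algorithm which decides whether a given endomorphism of $\PP^N$ over $\overline{\QQ}$ is PCF.
\end{corollary}

Suppose next that $f$ is a regular polynomial endomorphism, with hyperplane at infinity $H$. The relative critical height $\hcrit(f)-\hcrit(f|_H)$ of~\cite{regular} is non-negative. For $f(\mathbf{X})=A\mathbf{X}^d+\mathbf{b}$ it is written there as a sum of non-negative local escape rates $\Delta_{f,v}(C_f)$, whose vanishing loci generalize the Mandelbrot set. We obtain an analogue of the fact that, for algebraic $c$, the map $z^d+c$ is PCF just when $c$ lies in the Mandelbrot set at every place.

\begin{corollary}\label{cor:poly}
A regular polynomial endomorphism $f$ over $\overline{\QQ}$ is PCF if and only if $f|_H$ is PCF and the relative critical height of $f$ vanishes. For $f(\mathbf{X})=A\mathbf{X}^d+\mathbf{b}$, the last condition says that $\Delta_{f,v}(C_f)=0$ at every place $v$.
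\end{corollary}

For polarized endomorphisms in general, a hypersurface of height zero need not be preperiodic, as Ghioca, Tucker, and Zhang showed~\cite{gtz}. Outside of algebraic groups, the closest positive results that we know are those of Ghioca, Nguyen, and Ye for split maps of $(\PP^1)^N$~\cite{gny}, of Dujardin, Favre, and Ruggiero for regular polynomial endomorphisms of the plane, under a hypothesis at infinity~\cite{dfr}, and of Gauthier and Taflin for general maps and subvarieties of bounded degree~\cite{gt}. Theorem~\ref{th:main} allows any map, but concerns only the critical locus. We do not settle the following.

\begin{question}
Can an endomorphism of $\PP^N$ have a hypersurface of canonical height zero which is not preperiodic?
\end{question}

The proof goes as follows. Suppose that $\hcrit(f)=0$, and that a critical component has infinitely many images $Y_n$. Over $\CC$, most of $Y_n$ consists of graphs of a definite size, and in the limit we get an invariant measure on germs of hypersurfaces. Arithmetic equidistribution shows that these limiting hypersurfaces can only cross one another at dynamically typical points. From this we deduce that their conormals span a holomorphic bundle, in which the law of the conormal is locally constant. Such a structure survives pulling back through a critical point only if $Y_n$ is tangent to a direction of positive probability. Those directions form an algebraic web, so a theorem of Jouanolou bounds $\deg(Y_n)$ along a subsequence, and Northcott's theorem applies after all.

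The limiting objects are in the spirit of the laminar and woven currents of~\cite{bls, dinh}. The main outside inputs are Yuan's equidistribution theorem~\cite{yuan}, the normal forms of Berteloot, Dupont, and Molino~\cite{bdm}, and Ledrappier's invariance principle~\cite{led}.

Section~\ref{sec:local} collects estimates valid for any endomorphism over $\CC$, and Section~\ref{sec:heights} contains what we need about heights. We construct the limiting hypersurfaces in Section~\ref{sec:sheets}, and study their conormals in Section~\ref{sec:fol}. The theorem and its corollaries are proved in Section~\ref{sec:global}.

\section{Estimates on inverse branches}\label{sec:local}

Let $f$ be an endomorphism of $X=\PP^N(\CC)$ of degree $d\geq 2$, with $N\geq 2$. We refer to~\cite{demailly, ds} for background. The Green current $T$ has H\"older continuous local potentials, and $f^*T=dT$. The measure $\mu=T^N$ is mixing, its support $J$ is totally invariant, and its Lyapunov exponents are positive~\cite{bd}.

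For a local analytic cycle $P$ of pure dimension $p$, put $\mu_P=[P]\wedge T^p$. This measure depends continuously on $P$, and gives no mass to analytic sets of dimension less than $p$. Its mass is locally bounded in terms of the volume of $P$, and is $\deg(P)$ if $P$ is algebraic. If $g$ is an inverse branch of $f^n$, then
\begin{equation}\label{eq:scale}
\mu_{g(P)}=d^{-np}g_*\mu_P.
\end{equation}
We often use that, on a connected manifold $P$, a holomorphic identity valid on a set of positive $\mu_P$-measure is valid everywhere.

A \emph{ball} $B$ is a Euclidean ball, relatively compact in some holomorphic chart, and $tB$ is its concentric dilate. We write $B(x,r)$ for a Fubini--Study ball. We fix a countable base of \emph{basic} balls, to which we add the rational balls of any chart that we later single out. The letters $c$ and $C$ denote positive constants which may change from line to line.

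\begin{lemma}\label{lem:core}
Every ball $B$ has an open subset $B^\circ$, with $\mu(B\setminus B^\circ)=0$, such that the following holds. For each compact $E\subseteq B^\circ$ there is a $c>0$ such that $\mu_P(B)\geq c$ for every closed pure-dimensional analytic subset $P$ of $B$ meeting $E$.
\end{lemma}

\begin{proof}
Identify $B$ with the unit ball, and write $T=dd^cG$ near $\overline{B}$. Let $v\geq G$ be the continuous plurisubharmonic function with $(dd^cv)^N=0$ and $v=G$ on $\partial B$~\cite{bt}. Put $B^\circ=\{v>G\}$. The standard inequality
\[(dd^c\max\{G,v\})^N\geq 1_{\{G\geq v\}}(dd^cG)^N\]
shows that $\mu(B\setminus B^\circ)=0$.

Choose $\delta>0$ so small that $w=v+\delta(|z|^2-2)$ exceeds $G$ on $E$. Then $O=\{w>G\}$ is a neighbourhood of $E$, relatively compact in $B$. If $p=\dim P$, the comparison principle on $P$ gives
\[\mu_P(O)\geq\int_O[P]\wedge(dd^cw)^p\geq \delta^p\int_O[P]\wedge(dd^c|z|^2)^p,\]
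and Lelong's inequality bounds the last term from below.
\end{proof}

Call $x$ a \emph{core point} if $x\in B^\circ$ for every basic ball $B$ containing $x$. Almost every point, with respect to $\mu$, is a core point.

Let $(\hat{X},\hat{f},\hat{\mu})$ be the natural extension of $(X,f,\mu)$. Its points are backward orbits $\hat{x}=(x_0,x_{-1},\ldots)$, and given $x_0$, successive preimages are chosen uniformly. Write $g_n$ for the inverse branch of $f^n$ taking $x_0$ to $x_{-n}$. For a ball $U$, the $\hat{x}$ with $x_0\in U$ and with every $g_n$ defined on $U$ form the product of a set of sequences $(g_n)$ with $U$. On this set $\hat{\mu}$ is a product measure, whose second factor is $\mu|_U$.

Let $2\alpha$ be the smallest Lyapunov exponent, and fix $\epsilon_0>0$ very small compared with $\alpha$. By~\cite[Theorem~1.4]{bdm} there is a measurable $r:\hat{X}\to(0,1]$, with $r(\hat{f}^{\pm1}\hat{x})\geq e^{-\epsilon_0}r(\hat{x})$, such that the following hold almost everywhere. The $g_n$ are defined on $B(x_0,r(\hat{x}))$, and $\Lip(g_n)\leq e^{-\alpha n}/r(\hat{x})$. This ball carries a chart $\psi_{\hat{x}}$ centred at $x_0$, with $\Lip(\psi_{\hat{x}}^{\pm1})\leq 1/r(\hat{x})$. For large $n$, the maps $\psi_{\hat{f}^{-n}\hat{x}}\circ g_n\circ\psi_{\hat{x}}^{-1}$ are polynomial, of degree bounded in terms of $f$.

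\begin{lemma}\label{lem:poly}
There is a $q$, depending only on $f$, with the following property. Suppose that $r(\hat{x})\geq 1/L$, that $\Phi$ is a chart on $B(x_{-n},1/L)$ with $\Lip(\Phi^{\pm1})\leq L$, and that $n$ is large in terms of $L$. Then on $B(x_0,r(\hat{x})/2)$ we have
\[\Phi\circ g_n=R\circ\psi,\]
where $R$ is a polynomial map of degree at most $q$, and $\psi$ is a chart satisfying $\Lip(\psi^{\pm1})\leq 2L$ and $|\psi-\psi_{\hat{x}}|\leq e^{-n}$.
\end{lemma}

\begin{proof}
The map $\Phi\circ\psi_{\hat{f}^{-n}\hat{x}}^{-1}$ has bounded oscillation on a ball of radius $ce^{-2\epsilon_0n}$, and we evaluate it only within $Ce^{(\epsilon_0-\alpha)n}$ of the centre. Replacing it by a Taylor polynomial of large fixed degree gives
\[\Phi\circ g_n=R\circ\psi_{\hat{x}}+O\big(e^{-2n}\Lip(f)^{-n}\big).\]
The inverse of $g_n$ is $f^n$. So on a slightly smaller ball we have $R\circ\psi_{\hat{x}}=\Phi\circ g_n\circ\Theta$, with $\Theta$ holomorphic and within $O(e^{-2n})$ of the identity. Take $\psi=\psi_{\hat{x}}\circ\Theta^{-1}$.
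\end{proof}

We need a simple substitute for the density theorem. Let $m$ be a finite Borel measure and $E$ a Borel set. For each $n$, let $(U_{n,i})_i$ be disjoint Borel sets, whose diameters tend to $0$ uniformly as $n\to\infty$. Approximating $E$ and its complement by compact sets, we see that
\begin{equation}\label{eq:density}
\sum_i\min\{m(U_{n,i}\cap E),\ m(U_{n,i}\setminus E)\}\longrightarrow 0.
\end{equation}

\begin{lemma}\label{lem:branches}
Suppose that $\mu(E)>0$. For almost every $y$ there is an $L$ such that the following holds for every ball $U\subseteq B(y,1/(2L))$ with $\mu(U)>0$, every $\delta>0$, and all large $n$. At least $\mu(E)d^{nN}/4$ inverse branches $g$ of $f^n$ satisfy
\[\mu(U\setminus g^{-1}(E))\leq\delta\]
and come from a backward orbit $\hat{x}$ of $y$ with $r(\hat{x})\geq 1/L$.
\end{lemma}

\begin{proof}
Choose $L$ so that $r(\hat{x})\geq 1/L$ with probability at least $1-\mu(E)/2$, given $x_0=y$. The corresponding sets $g(U)$ are disjoint, each has measure $d^{-nN}\mu(U)$, and they cover all but $\mu(E)\mu(U)/2$ of $f^{-n}(U)$. By mixing,
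\[\sum_g\mu(E\cap g(U))\geq\tfrac12\mu(E)\mu(U)-o(1).\]
By~\eqref{eq:density}, the branches violating the stated inequality contribute $o(1)$.
\end{proof}

Away from $C_f$, the map $f$ acts on covectors by $f_*\xi=(Df^*)^{-1}\xi$. It thus lifts to a rational self-map of the bundle $\PP(T^*X)$ of cotangent lines. The use of Siu's theorem in the next proof follows an idea in~\cite{dfg}.

\begin{lemma}\label{lem:web}
Let $\mathcal{W}_x\subseteq\PP(T_x^*X)$ be sets of $s$ lines, with $f_*\mathcal{W}_x=\mathcal{W}_{f(x)}$ for almost every $x$. Suppose that on a ball $D$ with $\mu(D)>0$ these lines are spanned, almost everywhere, by nowhere vanishing holomorphic $1$-forms $\xi_1,\ldots,\xi_s$. Then the Zariski closure $\mathcal{Y}\subseteq\PP(T^*X)$ of the graphs of the $[\xi_i]$ has pure dimension $N$, and is invariant under the lift of some iterate of $f$.
\end{lemma}

\begin{proof}
Let $v$ and $v'$ be holomorphic vector fields on $X$, with no $\xi_i(v')$ identically zero. For the claim on the dimension, it is enough to show that the functions $\varphi_i=\xi_i(v)/\xi_i(v')$ are algebraic.

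Let $\zeta\geq 0$ be a cut-off function in $D$, equal to $1$ near a compact set of positive measure. Lemma~\ref{lem:branches} gives a ball $U\Subset D$, with $\mu(U)>0$, on which no $\xi_i(v')$ vanishes, and at least $cd^{nN}$ contracting branches $g:U\to\{\zeta=1\}$ of $f^n$. Each $Dg^*$ permutes the line fields $[\xi_i]$, since some one permutation is correct on a set of positive measure. This proves the invariance.

For each $j$, put
\[a=\det(Df^n)\,(f^n_*\xi_j)(v),\qquad b=\det(Df^n)\,(f^n_*\xi_j)(v').\]
Trivializing the determinant by homogeneous coordinates, we regard these as holomorphic functions on $D$. The function $\log\|a,b\|$ is at most $Cd^n$ on compact sets, and at least $-Cd^n$ at the image under $g$ of the centre of $U$. It is therefore $O(d^n)$ in $L^1_{\mathrm{loc}}$. If $\omega$ is the Fubini--Study form, then $f^{n*}\omega$ has local potentials which are $O(d^n)$ uniformly.

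Let $G_{n,j}=(f^n,a/b):D\dashrightarrow X\times\PP^1$, and let $\omega'$ be the product K\"ahler form on the target. The Chern--Levine--Nirenberg inequality gives
\[\int_{\operatorname{supp}\zeta}(G_{n,j}^*\omega')^p\wedge\omega^{N-p}\leq Cd^{np}.\]
So the positive currents $d^{-nN}\sum_j(G_{n,j})_*(\zeta[D])$ have bounded mass, and by Cauchy--Schwarz their boundaries have mass $O(d^{-n/2})$. Any limit is a positive closed $(1,1)$-current on $X\times\PP^1$. It dominates $c$ times the graph of each $\varphi_i$ over $U$, since every $g$ contributes a copy of that graph. By the theorems of Siu and Chow, the graph lies in an algebraic hypersurface.
\end{proof}

\section{Cycles of small height}\label{sec:heights}

Now let $f$ be defined over a number field $K\subseteq\CC$, which we enlarge when convenient. Give $\mathcal{O}(1)$ its canonical adelic metric~\cite{zhang}. For an effective cycle $Q$ over $K$ of pure dimension $p$, with real coefficients, let $\hat{h}(Q)$ be the arithmetic intersection number of $Q$ with $p+1$ copies of this metrized line bundle. This is linear in $Q$ and non-negative, and it agrees with $\hat{h}_f$ on divisors. We have $\hat{h}(\PP^N)=0$ and $\hat{h}(f_*Q)=d^{p+1}\hat{h}(Q)$. In particular, images and preimages of hypersurfaces of height zero have height zero.

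At each place $v$ there is a measure $\mu_{Q,v}$ of mass $\deg(Q)$, equal to $\mu_Q$ at our chosen place. If a form $s$ vanishes on no component of $Q$, then by~\cite{clt}
\begin{equation}\label{eq:bezout}
\hat{h}(Q\cdot\operatorname{div}s)=\deg(s)\hat{h}(Q)+\sum_vn_v\int\log\|s\|_v\,d\mu_{Q,v},
\end{equation}
where $n_v=[K_v:\QQ_v]/[K:\QQ]$.

\begin{lemma}\label{lem:equi}
Let $Y$ be $\PP^N$ or a geometrically irreducible hypersurface of height zero. Let $Q_l$ be effective $p$-cycles on $Y$ with $\hat{h}(Q_l)\to 0$ and $\deg(Q_l)\to a\deg(Y)$. Suppose that no proper closed subset of $Y$ contains a component of $Q_l$ for infinitely many $l$. Then $\mu_{Q_l,v}\to a\mu_{Y,v}$ at every place.

If moreover $p\geq 1$ and $s$ does not vanish on $Y$, then
\[\limsup_{l\to\infty}\hat{h}(Q_l\cdot\operatorname{div}s)\leq a\,\hat{h}(Y\cdot\operatorname{div}s).\]
When the right side is zero, $\int\log\|s\|_v\,d\mu_{Q_l,v}\to a\int\log\|s\|_v\,d\mu_{Y,v}$ at every place.
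\end{lemma}

\begin{proof}
By~\cite[Theorem~3.6]{yuan}, for a generic sequence of subvarieties $Q\subseteq Y$ with $\hat{h}(Q)/\deg(Q)\to 0$, the measures $\mu_{Q,v}/\deg(Q)$ tend to $\mu_{Y,v}/\deg(Y)$. This gives the first claim, because the components of $Q_l$ whose ratio of height to degree exceeds $\hat{h}(Q_l)^{1/2}$ contribute $o(1)$ to the degree.

The function $\log\|s\|_v$ is upper semicontinuous, so
\[\limsup_{l\to\infty}\int\log\|s\|_v\,d\mu_{Q_l,v}\leq a\int\log\|s\|_v\,d\mu_{Y,v}.\]
For all but finitely many $v$ the right side vanishes and $\|s\|_v\leq 1$. The other two claims now follow from~\eqref{eq:bezout} and the non-negativity of $\hat{h}$.
\end{proof}

\emph{Until the proof of Theorem~\ref{th:main} is complete, we assume that $\hcrit(f)=0$ and that $f$ is not PCF.} Both conditions pass to iterates. Since the Lyapunov exponents are positive, we may thus assume that
\[\ell(x)=\log\|(Df_x)^{-1}\|\qquad\text{satisfies}\qquad\int\ell\,d\mu=-4\beta<0.\]

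Some critical component has an infinite orbit. Let $Z$ be the last critical component in that orbit, which we take to be defined over $K$. For $n\geq 0$ put
\[Y_n=f^{n+1}(Z),\qquad m_n=\frac{\mu_{Y_n}}{\deg(Y_n)}.\]
The $Y_n$ are distinct irreducible hypersurfaces of height zero, none is critical, and $f_*m_n=m_{n+1}$. Lemma~\ref{lem:equi}, applied on $\PP^N$, shows that $m_n\to\mu$, and that
\begin{equation}\label{eq:smallint}
\hat{h}(Y\cdot Y_n)/\deg(Y_n)\longrightarrow 0
\end{equation}
for every hypersurface $Y$ of height zero.

Finally, take $s$ to be the Jacobian form. Since $\hcrit(f)=0$, the last claim of the lemma shows that $\log\|s\|$ is uniformly integrable with respect to the $m_n$. As $-C\leq\ell\leq C-\log\|s\|$, so is $\ell$.

\section{The limiting sheets}\label{sec:sheets}

By a \emph{random pair} we mean $(x,n)$, with $x$ distributed according to $m_0$ and $n$ chosen independently and uniformly in $\{0,\ldots,M-1\}$. Write $x_n=f^n(x)$. The pair is \emph{$L$-good} if $f^n$ has an inverse branch $g$ on $B(x_n,1/L)$ with $g(x_n)=x$ and
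\[\Lip(f^{n-j}\circ g)\leq Le^{-\beta j}\qquad(0\leq j\leq n).\]
The next argument is a version of the construction of hyperbolic times in~\cite{abv}.

\begin{lemma}\label{lem:good}
For each $\epsilon>0$ there is an $L$ such that, for all large $M$, a random pair is $L$-good with probability at least $1-\epsilon$. Moreover, every $m_n$ is supported on $J$.
\end{lemma}

\begin{proof}
Put $\ell_i=\ell(x_i)$, and for $t>0$ and $p\geq 1$ put
\[b_i=(\ell_i-t)^++\Big(\frac{\ell_i+\cdots+\ell_{i+p-1}}{p}+3\beta\Big)^+.\]
By uniform integrability, the convergence $m_i\to\mu$, and the ergodic theorem for $\mu$, we may choose $t$ and $p$ so that $\int b_i\,dm_0<\epsilon\beta/16$ for all large $i$. The one-sided maximal inequality for sequences then shows that, with probability at least $1-\epsilon$,
\[b_{n-j}+\cdots+b_{n-1}\leq\beta j/8\qquad(1\leq j\leq n).\]
A sum of consecutive $\ell_i$ differs from the sum of the moving averages inside it by at most $2p$ terms, with weights in $[0,1]$. So for these pairs
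\[\ell_{n-j}\leq t+\beta j/8,\qquad \ell_{n-j}+\cdots+\ell_{n-1}\leq C-2\beta j.\]
By the inverse function theorem, $f$ has an inverse branch on $B(x_{i+1},ce^{-2\ell_i})$ taking $x_{i+1}$ to $x_i$, with Lipschitz constant $e^{\ell_i+\beta}$. If $L$ is large, induction on $j$ shows that these branches can be composed on $B(x_n,1/L)$, with the required bound.

Suppose that the points at distance more than $\delta>0$ from $J$ have $m_0$-measure greater than $\epsilon$. Since $m_n\to\mu$, there are $L$-good pairs with such an $x$, with $n$ arbitrarily large, and with $B(x_n,1/L)$ meeting $J$. Applying $g$ gives a point of $J$ within $e^{-\beta n}$ of $x$, a contradiction.
\end{proof}

A \emph{germ} $(A,x)$ will mean a germ of smooth hypersurface, identified with its infinite jet. It is \emph{$\rho$-flat} if, in the standard affine chart centred at $x$, it continues to a graph of slope at most $1$ over the ball of radius $\rho$ in $T_xA$. The $\rho$-flat germs form a compact set.

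\begin{lemma}\label{lem:flat}
For each $\epsilon>0$ there is a $\rho>0$ such that, for all large $M$, the germ $(Y_n,x_n)$ of a random pair is $\rho$-flat with probability at least $1-\epsilon$.
\end{lemma}

\begin{proof}
We discard, in several steps, sets of pairs of arbitrarily small probability. First keep only the $L$-good pairs, and write $r=1/L$.

Let $h$ be a local equation of $Y_0$ at a smooth point $x$, with $|h|\leq 1$. For large $n$ such that $(x,n)$ is good, with branch $g$, put
\[s_n(t)=\log\sup_{B(x_n,t)}|h\circ g|.\]
There is a $p$, depending on $L$, such that $s_{n'}(r)\leq s_n(r/2)$ for good times $n'\geq n+p$. Since $f$ is Lipschitz, $s_n(r/2)\geq-Cn-C(x)$. Telescoping in each class modulo $p$ gives
\[\sum_{n<M\text{ good}}\big(s_n(r)-s_n(r/2)\big)\leq CpM+O_x(1).\]
After discarding few pairs, then, $s_n(r)-s_n(r/2)$ is bounded. By Jensen's formula, the smooth hypersurface $g^{-1}(Y_0)$ has volume at most some $L_1$ in $B(x_n,r/2)$.

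Cover $X$ by finitely many balls $B$ with $2B$ of diameter less than $r/2$, and fix one of them. Let $\mathcal{A}_n$ be the family of those hypersurfaces $A=g^{-1}(Y_0)$, indexed by inverse branches $g$ of $f^n$ on $2B$, which are smooth, meet $B$, and have volume at most $L_1$. Their sum is at most $f^n_*[Y_0]$, so $\#\mathcal{A}_n\leq Cd^{n(N-1)}$ by Lelong's inequality. Also $\mu_A(B)\leq C$, and by~\eqref{eq:scale}
\[m_0(g(E))=d^{-n(N-1)}\mu_A(E)/\deg(Y_0)\qquad(E\subseteq A).\]

Choose points $p_0,\ldots,p_N$ spanning $X$ and lying on no $Y_n$. Let $\pi_i$ be the projection from $p_i$, and let $Q_i(A)$ be the ramification divisor of $\pi_i|_A$. On a resolution $\tilde{Y}$ of $Y_0$, the ramification divisor of $\pi_i\circ f^n$ has class $K_{\tilde{Y}}+Nd^n\mathcal{O}(1)$. Integrating $(f^{n*}\omega)^{N-2}$ over it shows that
\[\sum_{A\in\mathcal{A}_n}\operatorname{vol}Q_i(A)\leq Cd^{n(N-1)}.\]
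Discarding few pairs again, we may assume that all $\operatorname{vol}Q_i(A)\leq L_2$.

It remains to show that the $\mu_A$-measure of the points of $A\cap\overline{B}$ which are not $\rho$-flat tends to $0$ with $\rho$, uniformly over these $A$. From any sequence $A_l$ of them we may extract one for which $A_l\to A$ and $Q_i(A_l)\to Q_i$ as cycles in $2B$. Let $\Sigma$ be the union of the $Q_i$ and the singular locus of the support $|A|$. Then $\mu_A(\Sigma)=0$, so a small neighbourhood of $\Sigma\cap\overline{B}$ has small $\mu_{A_l}$-measure for large $l$.

Near a point of $|A|\setminus\Sigma$, some $\pi_i$ exhibits $|A|$ as a graph over a ball. There $A_l$ is a proper unramified cover of that ball, and hence a union of graphs converging uniformly to $|A|$. By compactness, one $\rho$ serves for all large $l$ outside the chosen neighbourhood of $\Sigma$.
\end{proof}

Let $\nu_M$ be the law of the germ $(Y_n,x_n)$. By Lemma~\ref{lem:flat}, we may restrict $M$ to a subsequence along which $\nu_M$ converges to a probability measure $\nu$ on germs. This measure projects to $\mu$. It is $f$-invariant, since $f$ acts continuously on jets off $C_f$.

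A \emph{box} is a product $\Pi=\Pi'\times\Pi''$ of a ball in $\CC^{N-1}$ and a disc, in affine coordinates $(z,w)$, all with rational data. A \emph{sheet} of $\Pi$ is the graph $A$ of a holomorphic function $\phi:\Pi'\to\frac12\overline{\Pi''}$. We write $h_A=c(w-\phi(z))$, with $c$ fixed so that $|h_A|\leq 1/2$ on $\Pi$. The sheets form a compact space, on which
\[\sigma_{\Pi,M}=\frac1M\sum_{n<M}\frac{1}{\deg(Y_n)}\sum_{A\subseteq Y_n}\delta_A\]
has mass at most $1$. Passing to a further subsequence, let $\sigma_{\Pi,M}\to\sigma_\Pi$ for every box.

For a measure $\sigma$ on sheets, let $\nu_\sigma$ be the measure $d\mu_A(x)\,d\sigma(A)$ on germs. We have $\nu_{\sigma_{\Pi,M}}\leq\nu_M$. On the other hand, for each $\rho$, finitely many boxes suffice to realize every $\rho$-flat germ on a sheet, at a point of $\frac12\Pi$. In the limit we obtain
\begin{equation}\label{eq:cover}
\nu_{\sigma_\Pi}\leq\nu\qquad\text{and}\qquad\nu\leq\sum_\Pi\nu_{\sigma_\Pi}|_{\frac34\Pi}.
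\end{equation}

A germ with conormal $\xi$ has \emph{type $\chi$} if $\frac1n\log\|f^n_*\xi\|\to-\chi$. By Oseledets' theorem, almost every germ has a type, and finitely many types occur. The type is invariant under $f$.

\begin{lemma}\label{lem:typical}
Let $S\subseteq X$ be countable. Then $\nu$-almost every germ has a representative $A$ which is disjoint from $S$, and whose type is $\mu_A$-almost everywhere constant.
\end{lemma}

\begin{proof}
The natural extension $\hat{\nu}$ of $\nu$ is a measure on pairs $(\hat{x},A)$, with $A$ a germ at $x_0$, and it projects to $\hat{\mu}$. By recurrence, almost surely there is a $\rho$ such that $g_n(A)$ is $\rho$-flat for infinitely many $n$. It is enough to treat, for each basic ball $U$, the pairs with $x_0\in U\subseteq B(x_0,r(\hat{x})/2)$.

Fix a sequence $(g_n)$ on $U$, and one such $\hat{x}$ giving rise to it. Let $(\hat{x}',A)$ be any of our pairs with the same branches. Apply Lemma~\ref{lem:poly} to $\hat{x}$, with charts $\Phi$ whose first coordinate vanishes on $g_n(A)$. Normalizing and passing to a limit, we find a non-zero polynomial $R$ of degree at most $q$ such that $R\circ\psi_{\hat{x}}$ vanishes on a representative $A$.

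Consider the space of all $R$ of degree at most $q$ for which $R\circ\psi_{\hat{x}}$ vanishes on $A\cap S$. It is non-zero, and it is determined by a finite subset of $S$. If $x_0'\in\overline{A\cap S}$, then $x_0'$ is a common zero of this space. So $x_0'$ lies in a countable union of hypersurfaces which depends only on $S$ and $\psi_{\hat{x}}$. That union is $\mu$-null, and Fubini's theorem proves the first claim.

Suppose that the second claim fails. Then there are $U$, $\chi$, $\delta>0$, and a set of pairs of positive $\hat{\nu}$-measure, with the following properties. The function $r$ is bounded below, the germ continues to a connected closed submanifold $A$ of $U$, and the proportion of $\mu_A$ having type $\chi$ lies in $[\delta,1-\delta]$. Let $\mathcal{N}_n$ be the set of germs $(g_n(A),x_{-n})$ arising from these pairs. By invariance, $\nu(\mathcal{N}_n)$ is bounded below.

If such a germ lies on a sheet $A'$ of $\Pi$, at a point of $\frac34\Pi$, then for large $n$ the set $g_n(A)$ is a connected component of $A'\cap f^{-n}(U)$. It has diameter $O(e^{-\alpha n})$, and by~\eqref{eq:scale} it has the same proportion of type $\chi$ as $A$. By~\eqref{eq:density}, the total $\mu_{A'}$-measure of such components tends to $0$. Dominated convergence and~\eqref{eq:cover} give $\nu(\mathcal{N}_n)\to 0$, a contradiction.
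\end{proof}

A \emph{packet} on a ball $B\Subset\Pi$ is a non-zero measure $\sigma\leq\sigma_\Pi$ such that, for each $y\in B$, the sheets through $y$ have measure zero. The \emph{sheets of the packet} are the members of its support. It has \emph{type $\chi$} if $\nu_\sigma$-almost every germ over $B$ does. To \emph{shrink} a packet is to make $B$ smaller, and restrict $\sigma$ to a neighbourhood of a chosen one of its sheets.

\begin{corollary}\label{cor:packets}
Almost every germ of type $\chi$ is the germ, at a point of $B$, of a sheet of a packet of type $\chi$ on some ball $B$.
\end{corollary}

\begin{proof}
For each box $\Pi$ and basic ball $B\Subset\Pi$, choose a countable subset of $B$ maximizing the $\sigma_\Pi$-measure of the sheets which meet it. Restrict $\sigma_\Pi$ to the sheets which avoid this subset and have type $\chi$ almost everywhere in $B$. By maximality, the result is zero or a packet. Now apply~\eqref{eq:cover} and Lemma~\ref{lem:typical}, with $S$ the union of the chosen subsets.
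\end{proof}

Packets $\sigma_1,\ldots,\sigma_j$ on $B$ are \emph{independent} if $dh_{A_1},\ldots,dh_{A_j}$ are linearly independent throughout $\overline{B}$, for all choices of their sheets. Near a transverse intersection of sheets, this can be arranged by shrinking. Independent packets define a measure
\begin{equation}\label{eq:lambda}
\lambda=d\mu_{A_1\cap\cdots\cap A_j}(x)\,d\sigma_1(A_1)\cdots d\sigma_j(A_j)
\end{equation}
on tuples $(A_1,\ldots,A_j,x)$ with $x\in B$. The next proposition is the main arithmetic step.

\begin{prop}\label{prop:cross}
Let $\sigma_1,\ldots,\sigma_j$ be independent packets on $B$.
\begin{enumerate}
\item Let $A_0=\{h_0=0\}\subseteq B$ be a smooth piece of an irreducible hypersurface $Y$ of height zero. Suppose that $dh_0,dh_{A_1},\ldots,dh_{A_j}$ are everywhere independent, for all choices of sheets. Then on $B$
\[\int\mu_{A_0\cap A_1\cap\cdots\cap A_j}\,d\sigma_1\cdots d\sigma_j\leq\mu_{A_0}.\]
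\item The image of $\lambda$ under $(A_1,\ldots,A_j,x)\mapsto(A_i,x)$ is at most $\nu_{\sigma_i}$. In particular, the image of $\lambda$ in $X$ is at most $\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
The first claim is local, so we may assume that the hypotheses hold near $\overline{B}$. For a tuple of sheets, write $P=A_0\cap A_1\cap\cdots\cap A_j$.

Given a proper Zariski closed $Y'\subseteq Y$, call a tuple \emph{bad} if the germ of $P$ at some point of $P\cap\overline{B}$ lies in $Y'$. Near the support of $\sigma_1\otimes\cdots\otimes\sigma_j$, the bad tuples form a closed set. This set is null, by induction on $j$. Indeed, if the first $j-1$ sheets are not bad, then $A_0\cap\cdots\cap A_{j-1}\cap Y'$ has countably many components, all of the dimension of $P$. A bad $A_j$ must contain one of them, and so must pass through one of countably many points.

We claim that for every $Y'$ and $\epsilon>0$ there are an effective cycle $Q$ over $K$, of codimension $j$ in $Y$, and a finitely supported measure $\sigma'$ on tuples, such that
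\begin{equation}\label{eq:approx}
\deg(Q)\leq\deg(Y),\qquad\hat{h}(Q)\leq\epsilon,\qquad\int[P]\,d\sigma'\leq[Q]\ \text{ on }B.
\end{equation}
Moreover, $Q$ has no component in $Y'$, while $\sigma'$ is as close as we like to $\sigma_1\otimes\cdots\otimes\sigma_j$ and is supported as close as we like to its support.

For $j=0$, take $Q=Y$. For the inductive step, take $M$ large in our subsequence, and put
\[W=\frac1M\sum_{n<M,\ Y_n\neq Y}\frac{Y_n}{\deg(Y_n)}.\]
By~\eqref{eq:smallint}, $\hat{h}(Y\cdot W)\leq\epsilon/2$. Since $\sigma_j\leq\sigma_\Pi$, there is a finitely supported $\sigma_j'$ approximating $\sigma_j$, with $\int[A]\,d\sigma_j'\leq[W]$.

With $W$ fixed, apply the inductive hypothesis along a sequence in which $\epsilon$ tends to $0$ and $Y'$ exhausts the proper closed subsets over $K$. Lemma~\ref{lem:equi} shows that the resulting cycles $Q$ eventually meet $W$ properly, with $\hat{h}(Q\cdot W)\leq\epsilon$. Then $Q\cdot W$ and $\sigma'\otimes\sigma_j'$ satisfy~\eqref{eq:approx}. Delete the bad tuples, which have small mass because they form a closed null set for the limit. Then delete the components of $Q\cdot W$ in $Y'$, which increases neither degree nor height. This proves the claim.

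Applying Lemma~\ref{lem:equi} once more gives $\int\mu_P\,d\sigma_1\cdots d\sigma_j\leq\mu_Y$. The left side is carried by $A_0$, which proves (1).

For (2), each sheet $A_i$ of $\sigma_i$ is a limit of sheets lying on the $Y_n$. Apply (1) to those sheets and the other $j-1$ packets, pass to the limit, and integrate over $A_i$.
\end{proof}

\section{Invariant foliations}\label{sec:fol}

Fix a type $\chi$ of positive probability. Conditioning $\nu$ on this type gives an invariant measure, which projects to $\mu$ by ergodicity. Let $\theta_x^\chi$ be the conditional law of the conormal line at $x$, and let $V_x^\chi\subseteq T_x^*X$ be the span of its support. We drop the superscripts while $\chi$ is fixed.

Invariance gives $f_*V_x\subseteq V_{f(x)}$. By ergodicity, $V_x$ has constant dimension $k$, and $f_*V_x=V_{f(x)}$ almost everywhere. At a typical core point $x^*$, choose $k$ typical germs of type $\chi$ with independent conormals. Corollary~\ref{cor:packets} gives independent packets $\sigma_1,\ldots,\sigma_k$ of type $\chi$ on a basic ball $B\ni x^*$, each having a sheet through $x^*$.

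\begin{lemma}\label{lem:miss}
Let $P=A_1\cap\cdots\cap A_k$, with $A_i$ a sheet of $\sigma_i$, and let $A$ be a sheet of any of these packets. Then $A$ either contains or misses each connected component of $P\cap B^\circ$.
\end{lemma}

\begin{proof}
We may assume that $k<N$. First, no $k+1$ sheets of these packets meet transversely at a point of $B^\circ$. Otherwise, let $Q$ be the irreducible component of their intersection in $B$ through that point. By Lemma~\ref{lem:core} we have $\mu_Q\neq 0$, so the sheets meet transversely at some point of the support of $\mu_Q$. Shrinking there gives $k+1$ independent packets for which the measure~\eqref{eq:lambda} is non-zero. By Proposition~\ref{prop:cross}(2), almost every tuple has all $k+1$ conormals in $V_x$, which is absurd.

We now rule out tangencies, by a perturbation of the kind used in~\cite[Section~6]{bls}. Say that $A$ is a sheet of $\sigma_1$, and that it meets $P$ at a point of $B^\circ$ without containing $P$ locally. The intersection is tangential. On $A_2\cap\cdots\cap A_k$ choose local coordinates $(z,w)$ with $P=\{w=0\}$. Each sheet $A'$ of $\sigma_1$ near $A$ cuts out a graph $w=\phi_{A'}(z)$. Restrict $z$ to a small disc on which $\phi_A$ has an isolated zero. By the first paragraph, no $\phi_{A'}$, and no difference $\phi_{A'}-\phi_{A''}$, has a simple zero on this disc.

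Among the sheets in a small open neighbourhood of $A$, choose $A'$ and a zero $a'$ of $\phi_{A'}$ of least multiplicity $m\geq 2$. For $A''$ close to $A'$, the function $\phi_{A''}$ then has a single zero $a''$ near $a'$, also of multiplicity $m$. By the definition of a packet, we can let $A''\to A'$ with $a''\neq a'$. Putting $z=a'+(a''-a')t$, we get
\[\frac{\phi_{A'}-\phi_{A''}}{(a''-a')^m}\longrightarrow b\big(t^m-(t-1)^m\big),\qquad b\neq 0.\]
The limit has a simple zero, and Hurwitz's theorem gives a contradiction.
\end{proof}

\begin{prop}\label{prop:holo}
There are a ball $U$ with $\mu(U)>0$ and a holomorphic submersion $(u_1,\ldots,u_k):U\to\CC^k$ such that the $du_i(y)$ span $V_y$ for almost every $y\in U$. All Lyapunov exponents of $f_*$ on $V$ are equal to $-\chi$.
\end{prop}

\begin{proof}
Choose a basic ball $\Omega$ with $x^*\in\Omega\Subset B^\circ$. The restriction of $\lambda$ to $x\in\Omega$ is non-zero, since $x^*$ is a core point. For almost every tuple, the conormals have type $\chi$ and span $V_x$. By Egorov's theorem, we may restrict $\lambda$ to a set of such tuples, of positive measure, on which
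\[\tfrac1n\log\|f^n_*dh_{A_i}(x)\|\qquad\text{and}\qquad\tfrac1n\log|\det(f^n_*|_{V_x})|\]
converge uniformly. The image of $\lambda$ in $X$ has a density at most $1$ with respect to $\mu$. Let $E$ be a set of positive measure on which this density is bounded below, each point of which is the marked point of one of our tuples.

By Lemma~\ref{lem:miss}, the restriction of $h_A$ to a component of $P\cap B^\circ$ is either zero or nowhere zero. In the second case, Harnack's inequality applies to $-\log|h_A|$ on $P$. Since $V_x$ is the conormal space of some $P$ when $x\in E$, we obtain
\begin{equation}\label{eq:harnack}
\operatorname{dist}(dh_A(x),V_x)\leq C|h_A(x)|\log\frac{1}{|h_A(x)|}\qquad(x\in E)
\end{equation}
for every sheet $A$ of our packets.

Apply Lemma~\ref{lem:branches} to $E$. Choose balls $\tilde{U}\Subset B(y,1/(2L))$ and $U\Subset\tilde{U}^\circ$ with $\mu(U)>0$. For each large $n$ choose one of the branches $g$ given there, in such a way that $\mu(U\setminus g^{-1}(E))\to 0$. For a sheet $A$ meeting $g(U)$, put
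\[s_A=\sup_{\tilde{U}}|h_A\circ g|,\qquad u_A=\frac{h_A\circ g}{s_A}.\]
Apply Lemma~\ref{lem:poly} to charts whose first $k$ coordinates are the $h_{A_i}$. It shows that the $u_A$ lie in a compact set $\mathcal{U}$ of non-zero holomorphic functions on $\tilde{U}$, independent of $n$. It also shows that each $g^{-1}(P)$ has bounded volume in $\tilde{U}$. By~\eqref{eq:scale} and Lemma~\ref{lem:core}, then,
\begin{equation}\label{eq:masses}
\mu_P(g(U))\leq Cd^{-n(N-k)},\qquad\mu_A(g(\tilde{U}))\geq cd^{-n(N-1)}.
\end{equation}

Let $\tau_{i,n}$ be the image in $\mathcal{U}$ of $d^n\sigma_i$, restricted to the sheets meeting $g(U)$. Since $\int\mu_A\,d\sigma_i\leq\mu$ and $\mu(g(\tilde{U}))\leq d^{-nN}$, the second inequality in~\eqref{eq:masses} bounds the mass of $\tau_{i,n}$. Let $\lambda_n$ be the image in $\mathcal{U}^k\times\overline{U}$ of $d^{nN}\lambda$, restricted to $x\in g(U)$, under
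\[(A_1,\ldots,A_k,x)\mapsto(u_{A_1},\ldots,u_{A_k},f^n(x)).\]
Its mass is bounded below, and its image in $\overline{U}$ is at most $\mu$. By the first inequality in~\eqref{eq:masses}, its image in $\mathcal{U}^k$ is at most $C\tau_{1,n}\otimes\cdots\otimes\tau_{k,n}$. These properties pass to limits $\lambda_\infty$ and $\tau_i$ along a subsequence.

Call $y$ \emph{free} if $\tau_i\{u:u(y)=0\}=0$ for all $i$. By Fubini's theorem, $\mu$-almost every point is free. For $\tau_1\otimes\cdots\otimes\tau_k$-almost every $(u_1,\ldots,u_k)$, the common zero set has codimension $k$ at each of its free points. To see this, add one function at a time, choosing a free point on each component obtained so far which has one. Almost surely the next function vanishes at none of the chosen points.

It follows that the support of $\lambda_\infty$ contains a point $(u_1,\ldots,u_k,y)$ at which the common zero set has codimension $k$. The map $(u_1,\ldots,u_k)$ is open near $y$, so it has generic rank $k$. Along a subsequence it is the limit of $(u_{A_1},\ldots,u_{A_k})$, for tuples $(A_1,\ldots,A_k,x)$ in our chosen set with $x\in g(U)$. Cauchy's inequality at $f^n(x)$ gives
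\begin{equation}\label{eq:size}
e^{-n\chi-o(n)}\leq s_{A_i}\leq Ce^{-\alpha n}.
\end{equation}

For almost every $y\in U$ we have $g(y)\in E$ for infinitely many $n$ in this subsequence. For these $n$, by~\eqref{eq:harnack} and~\eqref{eq:size}, there are bounded covectors $\xi_i\in V_{g(y)}$ within $Cns_{A_i}$ of $dh_{A_i}(g(y))$. Hence
\[du_{A_i}(y)=s_{A_i}^{-1}f^n_*\xi_i+O(ne^{-\alpha n}).\]
Since $f^n_*\xi_i\in V_y$, we get $du_i(y)\in V_y$. This proves the first claim, after making $U$ smaller.

The same formula gives $|\det(f^n_*|_{V_{g(y)}})|\geq e^{-nk\chi-o(n)}$, so the exponents on $V$ have sum at least $-k\chi$. Each is at most $-\chi$, because $V_x$ has a basis of type $\chi$. So all are equal to $-\chi$.
\end{proof}

We now use Ledrappier's invariance principle~\cite{led} (see also~\cite[Theorem~B]{av}), in the following form. Let $R$ be an invertible ergodic transformation of a standard probability space. Let $\mathcal{F}$ be a sub-$\sigma$-algebra with $R^{-1}\mathcal{F}\subseteq\mathcal{F}$, whose translates generate. Let $\Lambda$ be an $\mathcal{F}$-measurable linear cocycle, with $\log\|\Lambda^{\pm1}\|$ integrable and all exponents equal. Then for any invariant measure of the projectivized cocycle lying over the given measure, the fibre measures depend $\mathcal{F}$-measurably on the base point. The complex case follows from the real one by lifting to the circle-invariant measure on real lines.

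As in~\cite{av}, we apply this in both directions of time.

\begin{prop}\label{prop:constant}
We have $f_*\theta_x=\theta_{f(x)}$ almost everywhere. Moreover, on some ball of positive measure in $U$ there are isomorphisms $\iota(y):\CC^k\to V_y$, holomorphic in $y$, and a measure $\overline{\theta}$ on $\PP^{k-1}$, such that $\theta_y=\iota(y)_*\overline{\theta}$ almost everywhere.
\end{prop}

\begin{proof}
The natural extension of the conditioned measure $\nu$ gives an invariant measure on the bundle $\PP(V)$ over $\hat{X}$. Apply the invariance principle with $\mathcal{F}$ generated by $x_0$. The fibre measure at $\hat{x}$ depends only on $x_0$, so it is $\theta_{x_0}$. This proves the first claim.

Over $U$ we regard $V$ as a holomorphic bundle, with frame $du_i$. Let $g$ be an inverse branch, with image in $U$, on a connected open subset of $U$ meeting $J$. Then $Dg^*$ preserves $V$, and we write $\Lambda_g(y):V_{g(y)}\to V_y$ for its matrix. Fix a typical $y_0\in U$ and a ball $U_1\Subset U$ centred there. For a typical backward orbit $b=(y_{-n})$ of $y_0$, let $n_j$ be the times at which $y_{-n}\in U_1$. We claim that
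\[\Gamma_b(y)=\lim_{j\to\infty}\Lambda_{g_{n_j}}(y_0)\Lambda_{g_{n_j}}(y)^{-1}\]
exists uniformly near $y_0$, and is invertible.

Indeed, $n_{j+1}-n_j=o(n_j)$. The branch $\gamma$ taking $y_{-n_j}$ to $y_{-n_{j+1}}$ is defined, with image in $U$, on a ball of radius $ce^{-\epsilon_0n_j}$, and there $\|\Lambda_\gamma^{\pm1}\|\leq Ce^{\epsilon_0n_j}$. By Cauchy's inequality,
\[\Lambda_\gamma(g_{n_j}(y_0))\Lambda_\gamma(g_{n_j}(y))^{-1}=I+O(e^{-\alpha n_j/2}).\]
The quotient of consecutive terms in the limit is the conjugate of this matrix by $\Lambda_{g_{n_j}}(y_0)$. Since the exponents are equal, conjugating multiplies the error by $e^{o(n_j)}$. The claim follows.

Choose a set $\mathcal{B}$ of backward orbits of $y_0$, of positive probability, on which these estimates are uniform and $r$ is bounded below. Choose a small ball $U_2\subseteq U_1$ about $y_0$ on which they hold, such that the $\delta$-neighbourhood of $\partial U_2$ has measure $O(\delta)$. Almost every small radius has this property. Let $R$ be the first return map of $\hat{f}^{-1}$ to $\mathcal{B}\times U_2\subseteq\hat{X}$.

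Suppose that $R(b,y)=(b',y')$, with return time $t$, and write $g_n'$ for the branches of $b'$. In the trivialization $\Gamma$, the cocycle induced on $V$ is
\[\Gamma_{b'}(y')\Lambda_{g_t}(y)^{-1}\Gamma_b(y)^{-1}=\lim\Lambda_{g_n'}(y_0)\Lambda_{g_{t+n}}(y_0)^{-1},\]
the limit being taken over those $n$ with $g_n'(y_0)\in\frac12U_1$. This depends only on $(b,t,b')$. The cocycle has equal exponents, and the logarithms of its norm and inverse norm are $O(t)$, hence integrable.

Let $\mathcal{F}$ be generated by the itinerary $(b,t,b',t',\ldots)$ under $R$. Its translates generate, because the branches contract uniformly. By the invariance principle, $\Gamma_b(y)_*\theta_y$ is almost everywhere a function of the itinerary.

Finally, the itinerary is locally constant in $y$ at almost every $(b,y)$, by an argument of Ledrappier and Strelcyn~\cite{ls}. By the Borel--Cantelli lemma, $g_n(y)$ never lies on $\partial U_2$, and is at distance at least $e^{-\alpha n/2}$ from it for large $n$. So for a small ball $D\ni y$, each $g_n(D)$ lies in $U_2$ or is disjoint from it. In the first case, whether the later branches continue to a member of $\mathcal{B}$, and to which one, is the same at all points of $D$. Take $\iota=\Gamma_b^{-1}$ on $D$, for a typical $(b,y)$.
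\end{proof}

We now combine the types. For each $\chi$, the points near which $V^\chi$ and $\theta^\chi$ have the form given by Propositions~\ref{prop:holo} and~\ref{prop:constant} form an open set of positive measure. Off $C_f$, this set contains its preimage, so it has full measure. The $V^\chi_x$ are in direct sum, since they have different exponents.

From here on, let $\theta_x$ be the conditional law of the conormal under $\nu$ itself, let $V=\bigoplus_\chi V^\chi$, and let $k=\dim V$. We have proved the following.

\begin{corollary}\label{cor:structure}
We have $f_*\theta_x=\theta_{f(x)}$ almost everywhere. There is a ball $D$ in a chart $(z_1,\ldots,z_N)$, with $\mu(D)>0$, on which $V$ agrees almost everywhere with the span of $dz_1,\ldots,dz_k$, and
\[\theta_y=\iota(y)_*\overline{\theta}\quad\text{for almost every }y\in D.\]
Here the isomorphisms $\iota(y):\CC^k\to V_y$ are holomorphic in $y$, and $\overline{\theta}$ is a probability measure on $\PP^{k-1}$ carried by no hyperplane.
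\end{corollary}

\section{Global results}\label{sec:global}

Corollary~\ref{cor:structure} concerns limits of the $Y_n$, and we first transfer part of it to the $Y_n$ themselves. Over $D$, let $V$ denote the span of $dz_1,\ldots,dz_k$. Write $\pi=(z_1,\ldots,z_k)$, and $F_t$ for the fibres of $\pi$. All balls below are taken in this chart.

Call a germ \emph{vertical} if it is locally a union of fibres. On a connected smooth hypersurface $A\subseteq D$, the conormal lies in $V$ either everywhere or on a $\mu_A$-null set. So $\nu$-almost every germ over $D$ is vertical. Note also that an inverse branch, with image in $D$, on a ball in $D$ meeting $J$ sends fibres into fibres.

\begin{lemma}\label{lem:vertical}
For some $n$, the conormal of $Y_n$ lies in $V$ on a subset of $D$ of positive $m_n$-measure.
\end{lemma}

\begin{proof}
Suppose not, so that $k<N$. We first find an $n$, a ball $O\subseteq D$, and a measure $\tau$ on $\CC^k$ such that $Y_n$ is smooth and transverse to the fibres in $O$, and on $O$
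\begin{equation}\label{eq:eta}
\int\mu_{F_t}\,d\tau(t)\leq\mu,\qquad 0\neq\eta:=\int\mu_{Y_n\cap F_t}\,d\tau(t)\leq m_n.
\end{equation}

Choose $k$ independent packets on a small basic ball $B\subseteq D$, each with a sheet through a common core point. After shrinking, all of their sheets meet $B^\circ$ and are connected in $B$. By Lemma~\ref{lem:core} they are then vertical. So each $P=A_1\cap\cdots\cap A_k$ is a union of fibres, and
\[\int[P]\,d\sigma_1\cdots d\sigma_k=\int[F_t]\,d\tau(t)\]
for some $\tau$. The measure $\int\mu_{F_t}\,d\tau$ is non-zero, and is at most $\mu$ by Proposition~\ref{prop:cross}(2). Let $E\subseteq B$ be a compact set of positive measure on which its density is positive. Let $U\subseteq D$ be a ball to which Lemma~\ref{lem:branches} applies for $E$.

For large $n$ we have $m_n(U^\circ)>0$. So there is a smooth point $z\in U^\circ\cap J$ of $Y_n$ at which $Y_n$ is transverse to the fibre. Apply Lemma~\ref{lem:core} to the component of $Y_n\cap F_{\pi(z)}\cap U$ through $z$. We obtain a smooth open piece $A'\subseteq U$ of $Y_n$, transverse to the fibres, with $\mu_{A'\cap F_{\pi(z)}}\neq 0$. By continuity, $\mu_{A'\cap F_t}\neq 0$ for all $t$ near $\pi(z)$.

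These fibres fill an open subset of $U$ of positive measure, since $z\in J$. By Lemma~\ref{lem:branches}, some branch $g:U\to B$ of an iterate $f^l$ sends a part of it of positive measure into $E$. Hence some $P$ satisfies $\mu_{g(A')\cap P}\neq 0$. Now $g(A')$ is a piece of a component of $f^{-l}(Y_n)$, which has height zero. Shrink the packets near a point in the support of $\mu_{g(A')\cap P}$, and apply Proposition~\ref{prop:cross}(1). Transporting by $f^l$ and rescaling $\tau$ gives~\eqref{eq:eta}.

Renumber so that $n=0$. This changes neither $\nu$ nor the validity of Lemmas~\ref{lem:good} and~\ref{lem:flat}. Restrict $\eta$ to a compact subset of $O$, keeping its mass $|\eta|$ positive. We now weight the pairs $(x,n)$, with $n<M$, using $\eta$ in place of $m_0$.

Any limit of $\frac1M\sum_{n<M}f^n_*\eta$ is invariant and at most $\mu$, so it equals $|\eta|\mu$. Choose $L$ and $\rho$ so that the pairs which are not both $L$-good and $\rho$-flat have weight less than $|\eta|\mu(D)/2$. We can cover three quarters of the measure of $D$ by finitely many balls $U\Subset B^\circ$, where $2B\Subset D$ and $B$ is very small in terms of $L$ and $\rho$. For a contradiction, it suffices to show that for each such $U$ the good, flat pairs with $x_n\in U$ have weight tending to $0$.

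A $\rho$-flat germ at a point of $\overline{U}$ continues to a connected hypersurface $A=\{h=0\}$ in $2B$, with $h$ in a compact family of non-zero functions bounded by $1$. Put
\[w(A)=\int_B\mu_{A\cap F_{\pi(y)}}(\overline{U})\,d\mu(y).\]
We claim that $w(A)\to 0$ as the germ tends to a vertical one. The integrand tends to $0$ at every $y$ off the limiting hypersurface. By the Chern--Levine--Nirenberg inequality on the fibre, it is at most $C(1+|\log|h(y)||)$. These functions are bounded in $L^2(\mu|_B)$, by the exponential estimates of~\cite{dns}, and the claim follows.

Consider a good, flat pair with $x_n\in U$ and $n$ large. Its branch $g$ maps $2B$ into $O$. On $B$, write $\int[g^{-1}(F_t)]\,d\tau=\int[F_t]\,d\tau_g$. By~\eqref{eq:scale} and~\eqref{eq:eta} we have $\int\mu_{F_t}\,d\tau_g\leq d^{-nk}\mu$. Lemma~\ref{lem:core} then gives
\[\tau_g\leq Cd^{-nk}\pi_*(\mu|_B)\quad\text{on }\pi(\overline{U}).\]
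If $A$ continues the germ $(Y_n,x_n)$, another use of~\eqref{eq:scale} yields
\[\eta(g(A\cap U))\leq Cd^{-n(N-k-1)}d^{-nk}w(A)=Cd^{-n(N-1)}w(A).\]
By Lelong's inequality, there are at most $Cd^{n(N-1)}$ possibilities for $(g,A)$. So the pairs with $w(A)<\delta$ have weight at most $C\delta+o(1)$.

By the claim, the closure of the set of germs with $w(A)\geq\delta$ is a compact set containing no vertical germ. It is $\nu$-null, so its $\nu_M$-measure tends to $0$. As $\eta\leq m_0$, the remaining pairs have weight tending to $0$. Letting $\delta\to 0$ gives the contradiction.
\end{proof}

So far we have not used that $Z$ is critical.

\begin{proof}[Proof of Theorem~\ref{th:main}]
PCF maps have critical height zero~\cite[Theorem~2]{explicit}. For the converse we may take $N\geq 2$, and we continue to assume that $\hcrit(f)=0$ and that $f$ is not PCF.

Take $n$ as in Lemma~\ref{lem:vertical}. Let $z\in D\cap J$ be a smooth point of $Y_n$ whose conormal lies in $V_z$. Discarding an $m_n$-null set, we may assume two more things. First, for every $l$ and every $y\in f^{-l}(z)$, the image of $Df^l_y$ contains $T_zY_n$. This follows from generic smoothness of $f^{-l}(Y_n)\to Y_n$, with the reduced structures. Second, $z$ avoids the proper, totally invariant algebraic set outside which iterated preimages equidistribute to $\mu$~\cite{ds}. That set cannot contain $Y_n$, whose orbit is infinite.

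The point $z$ is the image under $f^{n+1}$ of a point of $Z$, which in turn has an iterated preimage $y_0\in D$. Thus $f^l(y_0)=z$ for some $l$, with $y_0\in D\cap J$ and $Df^l_{y_0}$ singular. The kernel of $(Df^l_{y_0})^*$ is exactly the conormal line of $Y_n$.

Near $y_0$, the map $(Df^l)^*$ sends $V$ into $V$, since it does so almost everywhere. Hence
\[\Lambda(y)=\iota(y)^{-1}\circ(Df^l_y)^*\circ\iota(f^l(y))\]
is a holomorphic $k\times k$ matrix. The kernel of $\Lambda(y_0)$ is the line $\kappa$ which $\iota(z)$ takes to the conormal of $Y_n$. By Corollary~\ref{cor:structure}, there are points $y\to y_0$ at which $\Lambda(y)$ is invertible and preserves $\overline{\theta}$. If $\overline{\theta}(\{\kappa\})=0$, then dominated convergence gives $\Lambda(y_0)_*\overline{\theta}=\overline{\theta}$. This is impossible, because the left side is carried by a hyperplane. So $\kappa$ is an atom of $\overline{\theta}$.

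There are countably many atoms, so the same $\kappa$ occurs for a set of $z$ of positive $m_n$-measure. Let $\mathcal{W}_x$ be the set of atoms of $\theta_x$ of mass $\overline{\theta}(\{\kappa\})$. Lemma~\ref{lem:web} gives a variety $\mathcal{Y}\subseteq\PP(T^*X)$ of pure dimension $N$, invariant under the lift of some $f^p$, each component of which dominates $X$. It contains the conormal variety of $Y_n$. Since no $Y_j$ is critical, it contains the conormal varieties of all $Y_{n+pj}$.

Some component of $\mathcal{Y}$ therefore contains infinitely many of these conormal varieties, and they are hypersurfaces in it. On a resolution of this component, the contact form of $\PP(T^*X)$ induces a twisted $1$-form. The form is non-zero, since the component dominates $X$, and it vanishes along each conormal variety.

By Jouanolou's theorem~\cite{jouanolou}, a non-zero twisted $1$-form on a projective manifold with infinitely many irreducible integral hypersurfaces has a non-constant rational first integral. All but finitely many of those hypersurfaces are then components of its fibres, and so have bounded degree. Thus infinitely many of the $Y_j$ have bounded degree.

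These $Y_j$ are defined over $K$ and have canonical height zero. By~\cite[Theorem~1]{explicit}, for effective divisors $W$ we have
\begin{equation}\label{eq:naive}
|\hat{h}_f(W)-h(W)|\leq C(f)\deg(W),
\end{equation}
with $C(f)$ explicit. So they also have bounded naive height, which contradicts Northcott's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bog}]
Periodic points are Zariski dense in every periodic subvariety~\cite{fakhruddin}, so (1) implies (2). Clearly (2) implies (3). Under (3), every component of $C_f$ has essential minimum zero, and hence height zero by Zhang's inequality~\cite[Theorem~1.10]{zhang}. Theorem~\ref{th:main} then gives (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decide}]
Compute the divisors $W_n=f^n_*C_f$ in turn. If $W_n$ is supported on $W_1\cup\cdots\cup W_{n-1}$, then $f$ is PCF. If $h(W_n)>C(f)\deg(W_n)$, then $\hcrit(f)>0$ by~\eqref{eq:naive}, and $f$ is not PCF. For a PCF map the first event occurs eventually. For any other map, Theorem~\ref{th:main} gives
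\[\frac{\hat{h}_f(W_n)}{\deg(W_n)}=\frac{d^n\,\hcrit(f)}{\deg(C_f)}\longrightarrow\infty,\]
so the second event occurs, and is detected by computing $h(W_n)$ to bounded precision.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
The critical height of $f$ is the sum of two non-negative terms, namely $\hcrit(f|_H)$ and the relative critical height. Apply Theorem~\ref{th:main} to $f$ and to $f|_H$. The last claim follows from the decomposition of the relative critical height into the non-negative terms $n_v\Delta_{f,v}(C_f)$~\cite[Section~4]{regular}.
\end{proof}

\end{document}
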